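# A restricted memory variable metric method with polynomial complexity for nonsmooth convex optimization on manifolds of constant curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** A randomized variable metric method is presented for minimizing a nonsmooth geodesically convex function on a unit ball in $n$-dimensional Euclidean, spherical or hyperbolic space. The objective is accessed through its values only. It may be a maximum of $D$ smooth convex functions, a piecewise algebraic function of degree $D$, or a Euclidean polyhedral function with integer slopes bounded by $D$. With $\ell=\log(nD/\varepsilon)$, the method finds an $\varepsilon$-minimizer in time $(n\ell)^{O(1)}$ with $n\ell^{O(1)}$ bits of memory. For these classes, this answers the question of Woodworth and Srebro on polynomial complexity with nearly linear memory. The metric is never stored. It is recomputed from the curvature of the level sets along a few stored subspaces of dimension $\ell^{O(1)}$. The main step is a theorem valid for every norm: the curvature along one suitably sampled subspace divides the Gaussian small-ball exponent by $\ell$.

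## 1 Introduction

We study the problem
$$\min f(x)\quad\text{s.t.}\quad x\in\mathcal X,$$
where $\mathcal X$ is a closed geodesic ball of radius 1 in $\mathbb R^n$, $S^n$ or $\mathbb H^n$, and $f$ is geodesically convex and nonsmooth.

Variable metric methods adapt to the shape of the level sets, at the price of an $n\times n$ matrix. Tang, Xing, Huang and Jian [1] developed a quasi-Newton bundle method for locally Lipschitz functions on Riemannian manifolds. To avoid the matrix, they added a limited-memory variant, whose convergence they left open. This raises a more basic question: can a method that keeps only a few vectors retain the benefit of a full metric?

For convex problems the question has a precise form. Cutting-plane methods need a number of oracle calls polynomial in $n$ and $\log(1/\varepsilon)$, and about $n^2$ bits. The subgradient method needs about $n$ bits, and $\varepsilon^{-2}$ calls. Woodworth and Srebro [2, Question 2] asked whether nearly linear memory is compatible with polynomially many calls.

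Most subsequent results are negative. Subquadratic memory rules out the optimal number of calls [3–6]. For feasibility problems with a separation oracle, it forces a superpolynomial number of calls [7, 8]. On the positive side, the recursive cutting-plane method [9] uses $n^{1+\delta}\log(1/\varepsilon)$ bits, but its number of calls is exponential in $n^{1-\delta}$. Linear systems can be solved in nearly linear space [10]. We know of no published method with subquadratic memory and a bound polynomial in $n$ and $\log(1/\varepsilon)$, even for a black-box maximum of polynomially many affine functions.

The contributions of this paper are the following.

- We give a method with running time $(n\ell)^{O(1)}$ and memory $n\ell^{O(1)}$, where $\ell=\log(nD/\varepsilon)$ and $D$ bounds the number of pieces, the degree, or the size of the slopes (Theorem 5.1). The method never sees the individual pieces. Random bits that are read more than once count as memory. The memory is optimal up to the factor $\ell^{O(1)}$, since the output alone needs $\Omega(n\log(1/\varepsilon))$ bits [2].
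- We prove that the average Hessians of an arbitrary norm along $O(\ell)$ subspaces of dimension $\ell^{O(1)}$ supply a Euclidean metric within a polynomial factor of that norm (Theorems 4.1 and 4.2).
- We show how to recompute such an average Hessian, including its singular part on the kinks, from the subspace and a short seed (Lemma 3.3).

The question in [2] concerns all Lipschitz convex functions, and we do not settle it in that generality. The structural assumption is used only in Lemma 3.1, to justify finite differences.

Several ingredients are borrowed. The outer loop is of the sampling type of [11]. Difference quotients at random points are used as in [12], and charts that straighten geodesics as in [13]. The stability argument in Theorem 4.1 follows the Stein kernel approach of [14, 15] and uses the inequality of [16]. Lemma 4.1 is in the spirit of the sampling theorem of Klartag and Regev [17].

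Section 2 collects notation and known results. Section 3 describes the method and analyzes the curvature estimate. Section 4 proves convergence, Section 5 bounds storage and time, and Section 6 concludes.

## 2 Preliminaries

### 2.1 The problem class

Let $n\ge2$, $D\ge2$ and $0<\varepsilon\le1$. Let $\mathcal X^+$ be the ball of radius $5/4$ concentric with $\mathcal X$. We identify it with a Euclidean ball centered at $0$ through the identity, the gnomonic chart or the Beltrami–Klein chart. This chart maps geodesics to segments and is bi-Lipschitz with an absolute constant. Hence the sets $S(t)=\{x\in\mathcal X:f(x)\le t\}$ are convex in the chart. Let $x^*$ be a minimizer and $f^*=f(x^*)$.

**Assumption 1.** The function $f$ is geodesically convex and $D$-Lipschitz on $\mathcal X$. An oracle returns $f(x)$ to any requested number of binary digits, and it answers a repeated query in the same way.

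**Assumption 2.** One of the following holds.

(A) Over each two-dimensional affine plane of the chart, the graph of $f$ lies in the zero set of a nonzero polynomial of degree at most $D$.

(B) $f$ is a maximum of at most $D$ geodesically convex functions on $\mathcal X^+$, whose first three derivatives in the chart are bounded by $D$.

(C) The space is $\mathbb R^n$, and $f$ is a maximum of finitely many affine functions with integer gradients of norm at most $D$.

Class (A) contains, for example, the largest eigenvalue of an affine symmetric matrix function, $\ell_1$ and $\ell_\infty$ regression, and maxima of convex polynomials. In class (C) the number of pieces is unrestricted.

### 2.2 Notation and some basic results

Put $\ell=\lceil\log_2(nD/\varepsilon)\rceil$, increased if necessary to exceed a large absolute constant. We write poly for $(n\ell)^{O(1)}$. The symbols $|\cdot|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ denote the Euclidean, Frobenius and trace norms. For $B\succ0$, let $|h|_B^2=h^{\rm T}Bh$ and $\gamma_B=N(0,B^{-1})$. The standard normal density on $\mathbb R$ is $\gamma$. Throughout, $k=\ell^{130}$, and $s\in\mathbb R^k$ and $G\in\mathbb R^n$ are standard Gaussian vectors.

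We use scales $\rho\gg r\gg\tau\gg\tau'$ and a still finer working precision. Each has the form $2^{-C\ell}$. The constants $C$ are fixed in this order, each large in terms of the earlier ones and of all exponents in poly. The symbol $\mathsf o$ denotes a *negligible* quantity, meaning one that these choices make smaller than $2^{-C'\ell}$ for any constant $C'$ needed where it is used. Stored random variables are roundings of exact ones, and we analyze the exact ones.

A point $x$ is *$\alpha$-deep* in a convex body $S$ if $x+\alpha(S-S)\subseteq S$. Let $\phi$ be the norm with unit ball $(S-x)\cap(x-S)$, and let $\|\cdot\|_S$ be the norm with unit ball $S-S$. Then
$$\|h\|_S\le\phi(h)\le\|h\|_S/\alpha .\tag{2.1}$$
All norms below are within a factor $2^{O(\ell)}$ of $|\cdot|$. By John's theorem there is a matrix $J$, unknown to the algorithm, with
$$|h|_J\le\phi(h)\le\sqrt n\,|h|_J .$$

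Let $\phi_\rho(z)=\mathbb E\phi(z+\rho G)$. Then $0\le\phi_\rho-\phi\le\mathsf o$, and the second and third derivatives of $\phi_\rho$ are at most $2^{O(\ell)}$. Since $|Hv|\le|v|\operatorname{tr}H$ for $H\succeq0$, every $2^{O(\ell)}$-Lipschitz convex function $\psi$ satisfies
$$\mathbb E|\nabla\psi(z+v+\rho G)-\nabla\psi(z+\rho G)|\le2^{O(\ell)}|v|/\rho .\tag{2.2}$$

**Theorem 2.1 (known results).** In (i)–(iii), $\nu\propto e^{-V}$ is a centered probability measure on $\mathbb R^n$, where $V$ is smooth and $aI\preceq\nabla^2V\preceq bI$ with $a>0$.

(i) [18] $\mathbb Exx^{\rm T}\preceq\mathbb E(\nabla^2V)^{-1}$.

(ii) [14, 19] Let $u_i$ solve $-\Delta u_i+\nabla V\cdot\nabla u_i=x_i$, and let $T$ be the matrix with rows $\nabla u_i$. Then $\|T\|\le1/a$, and $\mathbb E[x\psi]=\mathbb E[T\nabla\psi]$ for smooth $\psi$. In particular $\mathbb E\operatorname{tr}T=\mathbb E|x|^2$. Bochner's formula gives $\mathbb E\operatorname{tr}(T\,\nabla^2V\,T^{\rm T})\le\mathbb E|x|^2$.

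(iii) [16, Thm. 2.2] If $\mathbb E\|T-I\|_F^2\le\sigma$, then
$$\mathrm{KL}(\nu\,\|\,\gamma_I)\le\tfrac\sigma2\log\big(1+\mathbb E|\nabla V-x|^2/\sigma\big).$$

(iv) [20] If $B'\succeq B/\lambda$, then $\gamma_{B'}\{\phi\le\sqrt\lambda\,w\}\ge\gamma_B\{\phi\le w\}$.

(v) [21, Thm. 1.3] For independent centered symmetric $n\times n$ matrices $A_1,\dots,A_k$ of norm at most $K$, we have $\mathbb P(\|\sum A_a\|>t)\le2n\,e^{-t^2/(8kK^2)}$.

(vi) [22, 23] Let $V$ be convex and $\Lambda$-Lipschitz on $[-\Lambda,\Lambda]^d$. From any start, the Metropolis walk on a fine grid, followed by a uniform draw from its last cell, samples the density proportional to $e^{-V}$ within total variation $\delta$ in $(d\Lambda/\delta)^{O(1)}$ steps.

The walk in (vi) stores one grid point. By coupling, it is enough to evaluate $V$ with inverse polynomial error and failure probability.

## 3 Restricted memory variable metric method

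### 3.1 Algorithm description

The method follows a decreasing family of level sets. It maintains a deep point $x$ and a matrix $B$ within a polynomial factor of $J$. The matrix is the identity plus a sum of terms $\hat Z$, each specified by a short *record*.

For a matrix $\Xi=(\xi_1,\dots,\xi_k)\in\mathbb R^{n\times k}$ and $\beta>0$, define
$$F(\Xi)=\mathbb E_s\phi_\rho(\Xi s),\qquad Z(\Xi)=\beta\,\mathbb E_s\nabla^2\phi_\rho(\Xi s),$$
$$V(\Xi)=\tfrac12\sum_a|\xi_a|_B^2+\beta F(\Xi),\qquad\pi\propto e^{-V}.$$
The measure $\pi$ is log-concave. It is invariant under $\Xi\mapsto\Xi O$ for every orthogonal $O$. We write $\xi=\xi_1$, and $\Xi'$ for the remaining columns.

Let $\alpha=1/(50n^2)$ and $\vartheta=\alpha/(4c_0)$, where the absolute constant $c_0\ge1$ is specified in Theorem 4.3.

**Algorithm 1** (input: a target value $\hat f$)

1. Set $x=0$, $B=I$ and $\Delta=2D$.
2. For $i=0,1,\dots$, while $\Delta>\varepsilon/2$:
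   - Set $\Delta\leftarrow(1-\vartheta)\Delta$ and $S=S(\hat f+\Delta)$.
   - If $\lfloor2/\alpha\rfloor$ divides $i$, update $B$ by Procedure 1 for the norm $\phi$ of $(S,x)$.
   - Replace $x$ by the average of $\ell^2$ uniform samples from $S$.
3. Return $x$.

**Procedure 1** (metric update). Set $m=n\ell^2$ and $w=1$. Repeat the following $q=\lceil\log_\ell(2n\ell^2)\rceil$ times.

1. Set $\beta=m/w$. Sample $\Xi\sim\pi$ and a random seed.
2. Store the record $(x,\hat f+\Delta,\beta,\Xi,\text{seed})$. This adds to $B$ the matrix $\hat Z$ of Procedure 2.
3. Set $m\leftarrow m/\ell+2$ and $w\leftarrow k^2w$.

**Procedure 2** (curvature of a record). Expand the seed into $N=\mathrm{poly}$ pairwise independent bit strings. From the $i$th string draw $s$ and $G$, vectors $U,U'$ uniform on $[-\frac12,\frac12]^n$, a number $t_0$ uniform on $[0,\tau]$, and a number $u$ uniform on $[-\phi(\xi),\phi(\xi)]$.

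1. Put $p=\Xi s+\rho G$ and $X_i=X(p)$. Here $X(p)_{jj'}=\delta_j\delta_{j'}\phi(p)/r^2$, where $\delta_j$ is the central difference of step $r$ in coordinate $j$.
2. Put $g(t)=\nabla\phi\big(p+r(U+U')+(t-s_1)\xi\big)$. By bisection, find $t\in(t_0+\tau\mathbb Z)\cap[-\ell,\ell]$ with $\xi^{\rm T}g(t)\le u<\xi^{\rm T}g(t+\tau)$.
3. Put $y=g(t+\tau)-g(t)$ and $W_i=2\phi(\xi)\gamma(t)\,yy^{\rm T}/(\xi^{\rm T}y)^2$. If there is no such $t$, put $W_i=0$.

The result is $\hat Z=\frac\beta N\sum_i(X_i+3W_i)$.

**Remark 3.1.** We comment on the three routines.

(a) Procedure 2 does not use $B$. Each term of $B$ is therefore recomputed directly from the oracle, without recursion into older terms. This is what keeps the time polynomial.

(b) The matrices $W_i$ are BFGS-type secant terms, and they account for the kinks. The matrices $X_i$ account for the smooth part.

(c) The norm $\phi$ is evaluated by bisection along rays. Let $t=\hat f+\Delta$ with $\hat f\ge f^*$. If $x$ is $\alpha/2$-deep, it lies on a segment from $x^*$ to a point of $S$, which gives $f(x)\le t-2^{-O(\ell)}$. By convexity, $f$ crosses the level $t$ along every ray from $x$ with slope at least $2^{-O(\ell)}$. So $O(\ell)$ digits of $f$ suffice.

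(d) Gradients are replaced by forward differences of step $\tau'$. By convexity and (2.2), the expected error at each point is at most $2^{O(\ell)}\tau'/\rho$. Take a union bound over the $O(\ell/\tau)$ grid points, and note that an interval is selected with probability proportional to $\xi^{\rm T}y$. It follows that the computed $W_i$ is within $\mathsf o$ of the exact one, except with probability $\mathsf o$.

### 3.2 Well-definedness of the curvature procedure

In the next two lemmas, $\phi$ is the norm of $(S(t),x)$, where $t\ge f^*+\varepsilon/4$ and $x$ is $\alpha/2$-deep. We write $\Delta_h$ for the forward difference with step $h$.

**Lemma 3.1.** Under Assumptions 1 and 2, for every $\eta=2^{-O(\ell)}$ there is $h_0=2^{-O(\ell)}$ such that, for all $z$ and all $|h|\le h_0$,
$$\mathbb P\big(|\Delta_h^3\phi(z+\rho G)|>\eta|h|^2\big)\le\eta .$$

*Proof.* Condition on the component of $G$ orthogonal to $h$. The point then lies on a fixed line, with a unimodal density at most $1/\rho$. Let $\psi$ be the restriction of $\phi$ to this line, and let $\lambda=|h|$.

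*Case (A).* Consider a plane through $x$. Divide the given polynomial by the highest possible power of (value $-\,t$), and then set the value equal to $t$. The result is a nonzero polynomial that vanishes where the boundary of $S(t)$ meets the plane inside $\mathcal X$. Hence $\psi$ satisfies a nonzero polynomial equation of degree $O(D)$.

By Bézout's theorem, the line splits into $D^{O(1)}$ intervals on which $\psi$ is analytic and $\psi''$ is monotone. Discard the points within $\rho\eta D^{-O(1)}$ of their endpoints. Since $\psi''\ge0$ has integral at most $2^{O(\ell)}$, monotonicity gives $\psi''\le2^{O(\ell)}$ on what remains. Now $|\Delta_h^3\psi|/\lambda^2$ is at most the oscillation of $\psi''$ over an interval of length $3\lambda$. The integral of this oscillation is at most $2^{O(\ell)}\lambda$, and Markov's inequality finishes this case.

*Case (B).* Here $\phi$ is the maximum of at most $2D+2$ gauges. They are the gauges about $x$ of $\mathcal X$ and of the level sets in $\mathcal X^+$ of the pieces, together with their reflections. Discard the points within $\rho\eta/10$ of the origin, and cut the rest of the line into intervals of length $\lambda^{3/4}$.

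Each piece crosses the level $t$ along rays with slope at least $2^{-O(\ell)}$, as in Remark 3.1(c). By the implicit function theorem, a gauge that is active somewhere on an interval has third derivative at most $2^{O(\ell)}$ on all of it. So on each interval, $\psi$ is within $2^{O(\ell)}\lambda^{9/4}$ of a maximum of $2D+2$ quadratics. That maximum has $O(D^2)$ breakpoints. Therefore $|\Delta_h^3\psi|\le2^{O(\ell)}\lambda^{9/4}$ outside a fraction $O(D^2\lambda^{1/4})$ of the interval. This suffices when $\lambda$ is small.

*Case (C).* Here $\phi$ is the maximum of the two gauges of the ball and a polyhedral function $\phi_P$. The gradients of $\phi_P$ are $\pm a/\sigma_a$, where $a$ is an integer slope and $\sigma_a\ge2^{-O(\ell)}$ is the slack of that piece at $x$. Pieces with $\sigma_a>2D$ are redundant, and so are all but the longest among parallel gradients. The remaining gradients are $2^{-O(\ell)}$-separated.

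By (2.2), except with probability $2^{O(\ell)}\lambda^{3/4}$, the gradients of $\phi_P$ agree at the two ends of the segment of length $4\lambda^{3/4}$ centered at our point. Then $\phi_P$ is affine on that segment, and the argument of case (B) applies. ∎

Let $\bar\phi(p)=\mathbb E\phi(p+r(U+U'))$ and $H(p)=\nabla^2\bar\phi(p)\succeq0$. Since $r\ll\rho$,
$$\beta\,\mathbb E_{s,G}H(\Xi s+\rho G)=Z(\Xi)+\mathsf o .\tag{3.1}$$

**Lemma 3.2.** For every $z$ and $p=z+\rho G$, we have $\|X(p)-H(p)\|\le\mathsf o$ except with probability $\mathsf o$.

*Proof.* Differentiating a uniform average gives a central difference. Hence $H(p)_{jj'}=\mathbb E_hX(p+h)_{jj'}$ for a random vector $h$ with $|h|_\infty\le r$. The quantity $r^2(X(p+h)-X(p))_{jj'}$ is a mixed third difference. We use Djoković's identity [24]:
$$\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}\phi(p)=\sum_{e\in\{0,1\}^3}(-1)^{e_1+e_2+e_3}\,\Delta^3_{-\sum_je_jh_j/j}\,\phi\Big(p+\sum_je_jh_j\Big).$$
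With Lemma 3.1, it shows that for each $h$ we have $|X(p+h)_{jj'}-X(p)_{jj'}|\le32n\eta$ except with probability $8\eta$.

Let $R(p)$ be $r^{-2}$ times the sum, over the coordinates, of the central second differences of $\phi$ at $p$ between the points $p\pm2nre_j$. Then $\mathbb ER\le2^{O(\ell)}/\rho$. The cube $|h|_\infty\le2r$ lies in the cross-polytope of radius $2nr$. By convexity, $\phi$ differs on this cube from a supporting affine function at $p$ by at most $r^2R(p)$. So $|X(p+h)_{jj'}|\le2R(p)$ for $|h|_\infty\le r$.

For any $M$, it follows that
$$\mathbb E\big[|H_{jj'}-X_{jj'}|\,1_{R\le M}\big]\le32(n+M)\eta .$$
Choose $M=2^{O(\ell)}$ so that $\mathbb P(R>M)=\mathsf o$, then choose $\eta$, and then $r$. ∎

**Lemma 3.3.** Suppose that $J/P_1\preceq B\preceq P_2J$ with $P_1,P_2=\mathrm{poly}$, that $1/\mathrm{poly}\le\beta\le n\ell^2$, and that $\Xi\sim\pi$. If $N$ is a sufficiently large polynomial, then with probability at least $1-\ell^{-5}$,
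$$\hat Z\succeq-\mathsf oI\qquad\text{and}\qquad Z-\tfrac12B\preceq\hat Z\preceq\ell^{-4}B+P_3J .$$
Here $P_3$ is a polynomial that does not depend on $P_1$ or $P_2$.

*Proof.* By Lemma 3.2, we may replace each $X_i$ by $H(p_i)$. The estimator then becomes positive semidefinite, which gives the first claim. We may also assume that $\phi$ is smooth, by mollifying it far below the working precision. In this proof, norms and traces refer to coordinates in which $J=I$. Thus $|\nabla\phi|\le\sqrt n$.

*Step 1: integration by parts.* Given the other columns, a column has an even law, and its covariance is at most $B^{-1}$ by Theorem 2.1(i). So for a direction $v$ in that column,
$$\big(\mathbb E(\partial_vV)^2\big)^{1/2}\le\beta\sqrt n\,|v|+|v|_B\le\Gamma|v|,\qquad\Gamma=\mathrm{poly}.\tag{3.2}$$
Also $\mathbb E\partial_v^2V=\mathbb E(\partial_vV)^2$. For unit $v$, the conditional density of the $v$-coordinate of the column is at most $\mathbb E|\partial_vV|\le\Gamma$. Consequently the event $\mathcal E=\{1/R\le|\xi|\le R\}$ has probability at least $1-\ell^{-7}$ for some $R=\mathrm{poly}$.

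By rotation invariance we may write
$$p=|s|\,\zeta_1+\rho G,\qquad\xi=\zeta_1\cos\omega+\zeta_2\sin\omega .$$
Here $\zeta_1,\zeta_2$ are distributed as two columns under $\pi$, independently of $s$, and $\omega$ is the angle between $s$ and the first axis. Integration by parts in $\zeta_1$ gives
$$\mathbb E[\operatorname{tr}H(p)\mid s]\le n^{3/2}\Gamma/|s|,\qquad v^{\rm T}(\mathbb EZ)v\le\beta\sqrt n\,|v|\big(\beta\sqrt n\,|v|+|v|_B\big).\tag{3.3}$$

Let $\sigma_2(H)$ be the sum of the principal $2\times2$ minors of $H$. Each minor has the form
$$\bar\phi_{11}\bar\phi_{22}-\bar\phi_{12}^2=\partial_{12}(\bar\phi_1\bar\phi_2)-\tfrac12\partial_{11}(\bar\phi_2^2)-\tfrac12\partial_{22}(\bar\phi_1^2).$$
By (3.2) and convexity, $\mathbb E|\partial_iV\partial_jV-\partial_{ij}V|\le2\Gamma^2$. Two integrations by parts therefore give
$$\mathbb E\,\sigma_2(H(p))\le2n^3\Gamma^2 .\tag{3.4}$$

*Step 2: splitting the Hessian.* Fix $\delta=1/\mathrm{poly}$ with $5\beta\delta I\preceq B/2$. Write $H=H(p)$ and $b=\xi^{\rm T}H\xi$. For parameters $\theta$ and $M$, call $p$

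- *light* if $\operatorname{tr}H\le M$;
- *degenerate* if it is not light and $b<\theta|\xi|^2\operatorname{tr}H$;
- *heavy* otherwise.

On $\mathcal E$, degeneracy implies $|v^{\rm T}\xi|\le R\sqrt{n\theta}$, where $v$ is a top unit eigenvector of $H$. Given $(\zeta_1,s,G)$, this has probability at most $2\Gamma R\sqrt{n\theta}/\sin\omega$. The angle $\omega$ is independent of $|s|$, and $\mathbb E(1/\sin\omega)\le2$. By (3.3), some $\theta=1/\mathrm{poly}$ gives
$$\mathbb E[\operatorname{tr}H\,1_{\rm degenerate}1_{\mathcal E}]\le\delta\ell^{-7}.$$

At a heavy point, the matrix $H-H\xi\xi^{\rm T}H/b$ is positive semidefinite. Its trace is at most $|\xi|^2\sigma_2(H)/b\le\sigma_2(H)/(\theta M)$. By (3.4), some $M=\mathrm{poly}$ makes the mean of this trace at most $\delta\ell^{-7}$.

By Markov's inequality and (3.1), with probability $1-O(\ell^{-7})$ over $\Xi$, the event $\mathcal E$ holds, $\operatorname{tr}Z\le\mathrm{poly}$, and
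$$Z/\beta\preceq\mathbb E_{s,G}[H1_{\rm light}]+\mathbb E_{s,G}\big[H\xi\xi^{\rm T}H\,b^{-1}1_{\rm heavy}\big]+3\delta I .\tag{3.5}$$

*Step 3: the secant terms.* Fix such a $\Xi$. Let $\tilde p=p+r(U+U')$ and $\tilde y=\nabla\phi(\tilde p+\tau\xi)-\nabla\phi(\tilde p)$. Bisection selects a grid interval with probability $\xi^{\rm T}y/(2\phi(\xi))$. Hence, for every function $\chi$ with $\chi(0)=0$,
$$\mathbb E\big[2\phi(\xi)\gamma(t)\chi(y)/\xi^{\rm T}y\big]=\tau^{-1}\,\mathbb E\big[\chi(\tilde y)1_{|s_1|\le\ell}\big].\tag{3.6}$$
We have $\tilde y=\tau\tilde H\xi$, where $\tilde H$ is the average of $\nabla^2\phi$ over the segment. Since $\tilde H\xi\xi^{\rm T}\tilde H\preceq(\xi^{\rm T}\tilde H\xi)\tilde H$, formula (3.6) gives
$$\beta\,\mathbb EW_i\preceq Z+\mathsf oI .\tag{3.7}$$

Put $d(y)=\xi^{\rm T}y+\theta|\xi||y|$ and $W_i'=W_i\,\xi^{\rm T}y/d(y)\preceq W_i$. Averaging over $U$ and $U'$ gives
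$$\mathbb E\tilde y=\tau(H\xi+\mathsf o),\qquad\mathbb E\,d(\tilde y)\le\tau\big(b+\theta|\xi|^2\operatorname{tr}H+\mathsf o\big).$$
At a heavy point the last expression is at most $3\tau b$. By Cauchy–Schwarz, $\mathbb E[\tilde y\tilde y^{\rm T}/d]\succeq(\mathbb E\tilde y)(\mathbb E\tilde y)^{\rm T}/\mathbb Ed$. With (3.6), this yields
$$3\,\mathbb EW_i'\succeq\mathbb E_{s,G}\big[H\xi\xi^{\rm T}H\,b^{-1}1_{\rm heavy}\big]-\mathsf oI .$$

Moreover $\|W_i'\|_F^2\le2\phi(\xi)\theta^{-2}|\xi|^{-2}\operatorname{tr}W_i$, whose mean is at most poly by (3.7). So the pairwise independent matrices $H(p_i)1_{\rm light}+3W_i'$ have variance at most poly. By Chebyshev's inequality, for a large polynomial $N$ their average is within $\delta$ of its mean, except with probability $\ell^{-7}$. Together with (3.5), this proves $Z\preceq\hat Z+B/2$.

*Step 4: the upper bound.* By (3.1), (3.7) and (3.3), for any $\theta'\in(0,1)$,
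$$\mathbb E[\hat Z1_{\mathcal E}]\preceq A:=4\theta'B+9\beta^2n\,I/\theta'+\mathsf oI .$$
Markov's inequality for $\operatorname{tr}(A^{-1}\hat Z)$ gives $\hat Z\preceq n\ell^7A$, except with probability $2\ell^{-7}$. Take $\theta'=1/(8n\ell^{11})$. ∎

## 4 Global convergence

The first results of this section concern an arbitrary norm and do not use Assumption 2. Let $J/\mathrm{poly}\preceq B\preceq\mathrm{poly}\cdot J$. Suppose that
$$\gamma_B\{\phi\le w\}\ge e^{-m},\qquad1\le w\le\mathrm{poly},\qquad2\le m\le n\ell^2,\tag{4.1}$$
and let $\beta=m/w$ and $\Xi\sim\pi$. Write
$$h(s)=\beta\nabla^2\phi_\rho(\Xi s),\qquad z(t)=\mathbb E_s[h\mid s_1=t],$$
$$Z=\mathbb E_sh,\qquad Y=\mathbb E_s[s_1^2h],\qquad Z_0=z(0).$$

Two facts drive the argument. The Hessian of $V$ in the column $\xi$ is $B+Y$. The matrix $Z_0$ does not depend on $\xi$. We show that $Y$ is close to $Z_0$, and deduce that $\xi$ is nearly Gaussian given the other columns.

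**Lemma 4.1.** Let $K=\ell^{13}$. Except with probability $\mathsf o$,
$$Z_0\preceq\tfrac K2Y+\mathsf oI,\qquad Z\preceq\tfrac K2Y+\mathsf oI,\qquad Z_0\preceq\tfrac K2Z+\mathsf oI .\tag{4.2}$$
Moreover, with $M=B+Z$,
$$\mathbb E\big\|M^{-1/2}(Z_0-Y)M^{-1/2}\big\|_1\le3K\ell k^{-1/2}\,\mathbb E\operatorname{tr}(M^{-1}Z)+\mathsf o .\tag{4.3}$$

*Proof.* We first show that $z$ is nearly a polynomial on $[-1,1]$. Fix $\Xi$, and let $T_d$ be the matrix-valued Hermite coefficient tensors of $h$. Thus $\sum_d\|T_d\|^2=\mathbb E_s\|h\|_F^2\le2^{O(\ell)}$. For a unit vector $v\in\mathbb R^k$,
$$\mathbb E_s[h\mid v^{\rm T}s=t]=\sum_d\langle T_d,v^{\otimes d}\rangle\,\mathrm h_d(t),$$
where the normalized Hermite polynomials satisfy $|\mathrm h_d|\le2$ on $[-1,1]$. For independent uniform unit vectors $v,v'$, Cauchy–Schwarz gives
$$\mathbb E_v\|\langle T_d,v^{\otimes d}\rangle\|_F^2\le\|T_d\|^2a_d^{1/2},\qquad a_d=\mathbb E(v^{\rm T}v')^{2d}=\prod_{j<d}\frac{2j+1}{k+2j}.$$

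Put $d_0=\ell^2$. The first $d_0$ factors are at most $1/16$, and every factor is at most $(2j+1)/(2j+17)$. So for $d>d_0$,
$$a_d^{1/4}\le2^{-d_0}\Big(\frac{2d_0+15}{2d+1}\Big)^2 .$$
The terms of degree above $d_0$ therefore have expected supremum at most $2^{O(\ell)-\ell^2}$ on $[-1,1]$. By rotation invariance of $\pi$, we may take $v$ to be the first axis. Thus, except with probability $\mathsf o$, the function $z$ is within $\mathsf o$ of a matrix polynomial of degree $d_0$ on $[-1,1]$.

By Markov's inequality for derivatives, a scalar polynomial $P$ of degree $d_0$ exceeds half of its maximum modulus on a subinterval of length $1/(2d_0^2)$. Hence
$$\max_{[-1,1]}|P|\le K_0\,\mathbb E\big[s_1^2|P(s_1)|1_{|s_1|\le1}\big],\qquad K_0=O(\ell^{12}).\tag{4.4}$$
Apply this to the quadratic forms of the approximating polynomial. Since $z\succeq0$, we obtain
$$z(t)\preceq K_0\,\mathbb E_s[s_1^2h1_{|s_1|\le1}]+\mathsf oI\qquad\text{for }|t|\le1 .$$
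This gives (4.2).

By (4.4) and the Hahn–Banach theorem, there is a function $\omega$ with $|\omega|\le K_0$ such that $P(0)=\mathbb E[\omega(s_1)P(s_1)]$ for all such $P$. Let $\kappa(t)=\omega(t)-t^21_{|t|\le\ell}$, shifted by a negligible constant to have mean zero. Then $|\kappa|\le K$, and $Z_0-Y=\mathbb E_s[\kappa(s_1)h]+\mathsf o$ except with probability $\mathsf o$.

Put $\tilde h=M^{-1/2}hM^{-1/2}\succeq0$, and let $\Sigma_a$ be the matrix sign of $\mathbb E_s[\kappa(s_a)\tilde h]$. Then
$$\sum_{a=1}^k\big\|\mathbb E_s[\kappa(s_a)\tilde h]\big\|_1=\mathbb E_s\operatorname{tr}\Big(\tilde h\sum_a\kappa(s_a)\Sigma_a\Big)\le3K\ell\sqrt k\,\operatorname{tr}(M^{-1}Z)+\mathsf o .$$
The inequality uses Theorem 2.1(v) and $\|\tilde h\|\le2^{O(\ell)}$. The $k$ terms on the left have the same expectation under $\pi$, which proves (4.3). ∎

**Lemma 4.2.** We have
$$\mathbb E\phi(\xi)\le3kw,\qquad\mathbb E\,\xi^{\rm T}(B+Z_0)\xi\ge n-\mathsf o,\qquad\mathbb E\operatorname{tr}(M^{-1}Z)\le2Km+\mathsf o .$$

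*Proof.* If all columns satisfy $\phi\le w$, then $F\le kw$. Hence, by (4.1),
$$\beta\,\mathbb EF\le\beta\,\mathbb EF+\mathrm{KL}(\pi\,\|\,\gamma_B^{\otimes k})=-\log\int e^{-\beta F}d\gamma_B^{\otimes k}\le2km .$$
Jensen's inequality gives $F\ge\mathbb E|s_1|\,\phi(\xi)$, and the first bound follows.

Let $\psi(s)=\phi_\rho(\Xi s)$, and let $\mu(R)$ be its mean on the sphere of radius $R$. Let $\bar\mu$ be the mean of $\phi(\Xi\,\cdot)$ on the unit sphere. The function $\mu$ is convex and satisfies $0\le\mu(R)-R\bar\mu\le\mathsf o$. Therefore
$$\bar\mu-\mathsf o/R\le\mu'(R)\le\bar\mu .$$

Integration by parts gives $n=\mathbb E|\xi|_B^2+e$, where $e=\beta\,\mathbb E[\xi^{\rm T}\nabla_\xi F]$. By symmetry of the columns,
$$e=\frac\beta k\,\mathbb E\big[|s|\,\mu'(|s|)\big]\le\frac\beta k\,\mathbb E\bar\mu\;\mathbb E|s| .$$
It follows that $e\le\beta\,\mathbb EF/k\le2m$, and also that $e\le\beta\,\mathbb E\bar\mu/\sqrt k$.

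Next, $\xi^{\rm T}Z_0\xi=\beta\,\mathbb E_s[\partial_1^2\psi\mid s_1=0]$. After averaging over rotations, this is the second derivative of $\beta\psi$ in a uniform tangential direction. The base point has a uniform direction and radius $R\sim\chi_{k-1}$. The mean tangential second derivative on the sphere of radius $R$ is $\mu'(R)/R$. Hence
$$\mathbb E\,\xi^{\rm T}Z_0\xi=\beta\,\mathbb E\frac{\mu'(R)}R\ge\frac{\beta\,\mathbb E\bar\mu}{\sqrt{k-1}}-\mathsf o\ge e-\mathsf o .$$
This proves the second bound.

Finally, apply Theorem 2.1(i) to $\xi$ given $\Xi'$. It gives
$$\mathbb E\operatorname{tr}\big[(B+Y)^{-1}Y\big]=n-\mathbb E\operatorname{tr}\big[(B+Y)^{-1}B\big]\le n-\mathbb E|\xi|_B^2\le2m .$$
The map $A\mapsto\operatorname{tr}[(B+A)^{-1}A]$ is monotone on positive semidefinite matrices, and it grows by at most a factor $K$ when $A$ is multiplied by $K$. So (4.2) gives the third bound. ∎

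**Theorem 4.1.** Under (4.1), with probability at least $1-\ell^{-5}$,
$$\gamma_{(B+Z)/2}\{\phi\le k^2w\}\ge e^{-m/\ell-2}.$$

*Proof.* Let $Q=B+Z_0$, which is a function of $\Xi'$. Let $\nu$ be the law of $x=Q^{1/2}\xi$ given $\Xi'$. It is centered, and the Hessian of its potential is $P^{-1}$, where
$$P=Q^{1/2}(B+Y)^{-1}Q^{1/2}.$$
The eigenvalues of $P$ always lie between $2^{-O(\ell)}$ and $2^{O(\ell)}$. When (4.2) holds, we have $\|P\|\le K$ and $M\preceq K(B+Y)$, so
$$\|P-I\|_1=\big\|(B+Y)^{-1/2}(Z_0-Y)(B+Y)^{-1/2}\big\|_1\le K\big\|M^{-1/2}(Z_0-Y)M^{-1/2}\big\|_1 .$$
By Lemmas 4.1 and 4.2,
$$\mathbb E\|P-I\|_1\le\Lambda:=8K^3\ell m/\sqrt k .$$

Let $T$ be the matrix of Theorem 2.1(ii) for $\nu$. Expanding the square and using that theorem, we get
$$\mathbb E\operatorname{tr}\big[(T-P)P^{-1}(T-P)^{\rm T}\big]\le\mathbb E\operatorname{tr}P-\mathbb E|x|^2\le\Lambda+\mathsf o .$$
The last step uses $\mathbb E|x|^2\ge n-\mathsf o$ from Lemma 4.2. We have $\|P\|\le K$ except with probability $\mathsf o$, and $T$ and $P$ are always bounded by $2^{O(\ell)}$. Therefore
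$$\mathbb E\|T-P\|_F^2\le2K\Lambda,\qquad\mathbb E\|P-I\|_F^2\le2K\Lambda .$$
Since $k=\ell^{130}$, this gives $\mathbb E\|T-I\|_F^2\le8K\Lambda\le m\ell^{-9}/2$.

By Markov's inequality, except with probability $2\ell^{-6}$ over $\Xi'$,
$$\mathbb E_\nu\|T-I\|_F^2\le\frac m{2\ell^3},\qquad\mathbb E[\phi(\xi)\mid\Xi']\le3\ell^6kw .$$
The Fisher information in Theorem 2.1(iii) is at most $2^{O(\ell)}$. Hence $\mathrm{KL}(\nu\,\|\,\gamma_I)\le m/(2\ell)$.

The set $A=\{\phi\le6\ell^6kw\}$ has conditional probability at least $1/2$. By data processing,
$$\mathrm{KL}(\nu\,\|\,\gamma_I)\ge\tfrac12\log\frac1{\gamma_Q(A)}-\log2 .$$
Thus $\gamma_Q(A)\ge e^{-m/\ell-2}$. Finally, $Q\preceq K(B+Z)$ by (4.2), and Theorem 2.1(iv) completes the proof. ∎

We now return to the norms generated by Algorithm 1.

**Theorem 4.2.** Suppose that Assumptions 1 and 2 hold, and that Procedure 1 starts with $J/P_1\preceq B\preceq P_2J$. With probability $1-O(\ell^{-4})$, its output $B^+$ satisfies
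$$J/P_0\preceq B^+\preceq(1+\ell^{-4})^qB+2qP_3J .$$
Here $P_0$ is a polynomial that does not depend on $P_1$ or $P_2$.

*Proof.* At the start, $\gamma_B\{\phi\le1\}\ge2^{-O(n\ell)}\ge e^{-n\ell^2}$, so (4.1) holds. By Lemma 3.3, each step keeps $B$ within a polynomial factor of $J$, and $B+\hat Z\succeq(B+Z)/2$. By Theorems 4.1 and 2.1(iv), condition (4.1) then holds for the updated $B$, $m$ and $w$. There are $q=O(\ell)$ steps, each failing with probability $O(\ell^{-5})$. The upper bound follows from Lemma 3.3.

At the end, $m\le3$ and $w=k^{2q}\le(2n\ell^3)^{260}$. For any vector $y$, the set $\{\phi\le w\}$ lies in the slab $\{h:|y^{\rm T}h|\le w|y|_{J^{-1}}\}$. The $\gamma_{B^+}$-measure of this slab is at most $w|y|_{J^{-1}}/|y|_{(B^+)^{-1}}$, and it is at least $e^{-3}$. Hence $B^+\succeq J/(e^6w^2)$. ∎

**Theorem 4.3.** Suppose that Assumptions 1 and 2 hold and that $\hat f\ge f^*$. With probability $1-O(\ell^{-3})$, Algorithm 1 stores $O(\ell^2)$ records, keeps $B$ within a polynomial factor of the current $J$, and returns a point with $f(x)\le\hat f+\varepsilon/2$.

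*Proof.* Let $S$ and $S^+$ be consecutive level sets; the first one is $\mathcal X$. Move a point of $S$ a fraction $\vartheta$ of the way along the geodesic to $x^*$. Since $f^*\le\hat f$, convexity shows that it lands in $S^+$. In the chart, this fraction is at most $c_0\vartheta$ for an absolute constant $c_0$. Therefore
$$x^*+(1-\alpha/4)(S-x^*)\subseteq S^+\subseteq S .\tag{4.5}$$
So a point that is $\alpha$-deep in $S$ is $\alpha/2$-deep in $S^+$. There are $O(\ell/\alpha)$ iterations. Hence Procedure 1 is called $O(\ell)$ times, and every level set contains a ball of radius $2^{-O(\ell)}$.

The centroid of a convex body is $1/(n+1)$-deep. Shrinking the body toward its centroid by the factor $1-1/(10n)$ keeps at least $9/10$ of its volume. So a uniform point is $1/(10n(n+1))$-deep with probability at least $9/10$. Depth is a concave function of the point. The average of $\ell^2$ samples is therefore $\alpha$-deep, except with probability $\mathsf o$.

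The norms $\|\cdot\|_S$ increase during the run. By (4.5), they grow by a factor of at most 2 between consecutive calls of Procedure 1. By (2.1) and Theorem 4.2, the bound $B\succeq J/P_1$ then holds at all times, with $P_1=O(nP_0/\alpha^2)$.

Every earlier John matrix is at most $4n\alpha^{-2}$ times the current one. Also $(1+\ell^{-4})^{O(\ell^2)}\le2$. Hence $B\preceq P_2J$ at all times, with $P_2=O(n\ell^2P_3/\alpha^2)$. Neither $P_0$ nor $P_3$ depends on $P_1$ or $P_2$, so these choices are not circular.

The returned point lies in the last level set, which proves the last claim. ∎

## 5 Storage and running time

A record consists of $O(kn)$ numbers with $O(\ell)$ digits and a seed of $O((n+k)\ell)$ bits. Procedure 2 recomputes any entry of $\hat Z$ deterministically, in time poly and space $n\ell^{O(1)}$. The same therefore holds for $B$, whose entries are fixed dyadic numbers with $O(\ell)$ digits.

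To sample efficiently, we need coordinates adapted to $B$. The following lemma is elementary; see [10] for faster methods.

**Lemma 5.1.** Given such access to $B\succeq2^{-O(\ell)}I$, any entry of a fixed matrix $A$ with $\|A^{\rm T}BA-I\|\le\mathsf o$ can be computed in time poly and space $n\ell^{O(1)}$.

*Proof.* Let $B_j$ be the leading $j\times j$ block of $B$, let $d_j=\det B_j$, and put $d_0=1$. Let the $j$th column of $A$ be $(d_j/d_{j-1})^{1/2}B_j^{-1}e_j$, padded with zeros. Then $A^{\rm T}BA=I$. By Cramer's rule, each entry of $A$ is determined by three minors of $B$.

After scaling, a minor is an integer with $O(n\ell)$ bits. Modulo a prime larger than $n$, the traces of the powers of the submatrix are obtained by repeated matrix–vector products that store $O(n)$ residues. Newton's identities then give the minor modulo that prime. Chinese remaindering over $O(n\ell)$ primes of polynomial size recovers it exactly. Finally, we round the entry to $O(\ell)$ digits. ∎

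**Theorem 5.1.** Under Assumptions 1 and 2, there is a randomized algorithm that, with probability at least $2/3$, returns $x\in\mathcal X$ with $f(x)\le f^*+\varepsilon$. It uses
$$(n\ell)^{O(1)}\ \text{oracle calls and bit operations}\qquad\text{and}\qquad n\,\ell^{O(1)}\ \text{bits of memory},$$
where $\ell=\log(nD/\varepsilon)$. All queries and answers have $O(\ell)$ digits per number.

*Proof.* We first implement the two sampling steps, in the coordinates given by $A$. By Theorem 4.3, in these coordinates $\phi$ is poly-Lipschitz and $S$ has diameter at most poly.

The measure $\pi$ has all but a negligible part of its mass in a cube of polynomial size, on which $V$ is poly-Lipschitz. The function $F$ is estimated to inverse polynomial accuracy by averaging $\phi(\Xi s)$ over fresh Gaussian vectors $s$. So Theorem 2.1(vi) samples $\pi$ within any inverse polynomial distance, while storing $O(nk)$ numbers.

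For uniform sampling from $S$, use the potential $\lambda\max\{g-1,0\}$, where $g\le\phi$ is the gauge of $S-x$. The resulting law is within total variation $n/(\lambda-n)$ of the uniform one, so $\lambda=\mathrm{poly}$ suffices.

The subroutines are nested to constant depth. A sampler calls Lemma 5.1, which calls Procedure 2, which calls the oracle. Thus a run with $\hat f\ge f^*$ takes time poly and space $n\ell^{O(1)}$.

It remains to choose $\hat f$. Bisect an interval of length $O(D)$ that contains $f^*$, and abort any run that exceeds the time or space bound. Call a run successful if it returns a point whose value is verified to be at most $\hat f+\varepsilon/2+\mathsf o$. After a success, lower the upper end of the interval to $\hat f$; otherwise raise the lower end to $\hat f$. Keep only the best point found, starting from $x=0$, and stop when the interval has length $\varepsilon/4$.

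There are $O(\ell)$ runs. By Theorem 4.3, with probability $1-O(\ell^{-2})$ every run with $\hat f\ge f^*$ succeeds. In that case the lower end never exceeds $f^*$, and the best point has value at most $f^*+\varepsilon$. ∎

## 6 Conclusions

We have shown that a variable metric can be kept in nearly linear memory without losing polynomial complexity. For piecewise smooth, piecewise algebraic and integer polyhedral convex functions, a polylogarithmic number of stored vectors suffices. The dependence on the accuracy, and on the number of pieces or the degree, is polylogarithmic. The exponents obtained here are large, so the result is a complexity bound and not a practical method.

Two questions remain open. Theorem 4.1 holds for every norm, so the only obstacle to treating all Lipschitz convex functions is the measurement of the smooth part of the curvature in Lemma 3.2. The extension to manifolds of variable curvature also requires a new idea, because their convex sets need not be convex in a common chart.
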